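# Gaussian process regression at arbitrary locations in polylogarithmic time per observation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Gaussian process regression in fixed dimension can be carried out to accuracy $\epsilon$ in time polylogarithmic in the number $n$ of observations and in $1/\epsilon$, per observation. The locations are arbitrary, and the cost depends only polylogarithmically on the condition number. The covariance may be any radial kernel that is positive definite in all dimensions, including the squared exponential kernel, the inverse multiquadrics, and the Matérn kernels of every order. Our deterministic algorithm (1) inserts and deletes observations, (2) returns posterior means, posterior covariances, and entries of the inverse kernel matrix, and (3) maintains the log-likelihood. In particular, kernel systems and their log-determinants have nearly linear bit complexity. We deduce nearly linear algorithms for thin-plate spline and multiquadric interpolation, for sampling determinantal point processes, and for training Gaussian-kernel support vector machines. The method transfers the scale-by-scale peeling of Schäfer and Owhadi from elliptic solvers to kernel matrices. It rests on a screening estimate that needs neither a differential operator nor well-spaced points.

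## 1. Introduction

### 1.1. Products are cheap, inverses are not

Let $K=(k(x_a,x_b))_{a,b\le n}$ be a kernel matrix on points of $\mathbb R^d$, and let $D$ be a diagonal matrix of noise variances. Gaussian process regression, kernel ridge regression, and radial basis function interpolation all require solving systems with $\Theta=K+D$. Likelihood evaluation also requires $\log\det\Theta$.

For the standard kernels in fixed dimension, multipole-type methods multiply by $K$ in nearly linear time, wherever the points lie [10]. Whether $\Theta$ can also be *inverted* at this cost has been a long-standing question. Many algorithms do well in practice. The guarantees known to us restrict the points and the kernel, or grow polynomially with the condition number or the effective dimension.

**1.1.1. Our contribution.** We answer the question affirmatively for the kernels

$$
k(x,x')=\int_{[0,\infty)}e^{-t|x-x'|^2}\,\mathrm d\mu(t),\qquad \mu\ge 0. \tag{1.1}
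$$

By Schoenberg's theorem [25], these are exactly the continuous radial kernels that are positive definite in every dimension.

Suppose that the coordinates have $q$ bits, and that $N$ bounds the number of observations, the inverse noise level, and the inverse accuracy. We process an observation or a query in $(d+q+\log N)^{O(d)}$ bit operations. To our knowledge, even the resulting nearly linear bound for a single solve at arbitrary locations is new, already for the squared exponential kernel in the plane.

**1.1.2. Likelihoods.** The log-determinant is computed deterministically and to small *absolute* error, as likelihood ratios require.

**1.1.3. Sequential design.** Updating a dense Cholesky factor costs order $n^2$ per observation. Our bound holds for each operation in the worst case, also when each location is chosen using earlier answers.

**1.1.4. Scattered data interpolation.** The result extends to the conditionally positive definite kernels of thin-plate splines, polyharmonic splines, and multiquadrics.

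**1.1.5. Point processes and classification.** We sample determinantal point processes with kernel (1.1) in nearly linear time, however large the sample. For the Gaussian kernel, we also minimize general convex losses in nearly linear time, at every bandwidth.

**1.1.6. Limitations.** The results concern asymptotic complexity. The powers of the logarithm are large, and we report no experiments. Kernels outside the stated classes, such as compactly supported or oscillatory ones, are not covered. In dimension $\omega(\log n)$, high-accuracy kernel regression has conditional quadratic lower bounds [4].

### 1.2. Related work

**Sparse Cholesky factorization.** The closest results are those of Schäfer, Sullivan, and Owhadi [24], Schäfer, Katzfuss, and Owhadi [22], and Schäfer and Owhadi [23]. They give nearly linear factorizations of Green's matrices of elliptic operators of integer order, with Dirichlet boundary conditions and homogeneously distributed measurements. In that setting, their logarithmic factors are much smaller than ours. These assumptions persist in later theory [6]. They exclude clustered data, fractional smoothness, and the squared exponential kernel.

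**Hierarchical direct solvers.** The methods of [1, 19] compress blocks of $\Theta$ or of its Schur complements. Their cost depends on ranks that either grow with $n$ when $d\ge2$ or are not controlled a priori. For integer-order Matérn and polyharmonic kernels, [3] proves that accurate hierarchical approximations of the inverse exist. It does not give an algorithm with our guarantees.

**Iterative and low-rank methods.** Conjugate gradients with fast products [9] has an iteration bound of order $\sqrt{n/\sigma^2}$ at noise variance $\sigma^2$, up to logarithms. The preconditioners of [5] are effective in practice but lack a comparable worst-case bound. Nyström methods [20], the determinantal sampler of [2], and the support vector machine algorithms of [12] are fast when an effective rank is small. This rank can be proportional to $n$.

**Multiscale representations.** Several of our tools are standard. Splitting a kernel by scale is the basis of [16], and nested polynomial interpolation is that of $\mathcal H^2$-matrices [13]. Multiresolution approximations of Gaussian processes [17] obtain fast inference by imposing conditional independence. We prove that the unmodified process has the independence we need, up to exponentially small errors. State-space methods cover $d=1$ [14], and [15] maintains Gaussian kernel products dynamically.

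**Decay of inverses.** General estimates for banded matrices [8] give a decay length proportional to the square root of the condition number. We use the exponential conjugation of Combes and Thomas [7]. For Gaussian mixtures, it yields the square root of the *logarithm* of the condition number.

### 1.3. The idea in brief

The recovery algorithm of [23] rests on three observations, and we use each of them.

**1:** Once the coarse scales are removed, the remaining interactions are exponentially local. **2:** Local objects can be sorted into a few colors, such that those of one color do not interfere. In [23], this lets one query reveal a whole color. Here, it means that one observation affects at most one object per color. **3:** Peeling off the scales takes logarithmically many stages, so exponential locality can pay for the errors amplified along the way.

The obstacle is the first observation, whose proof in [24] uses a local precision operator. We instead remove the coarse part of the *covariance*, by deleting the small values of $t$ from (1.1). Each remaining Gaussian stays almost positive under conjugation by an exponential weight. This property survives sums and restriction to arbitrary point sets, and it forces the inverse to decay.

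## 2. Our method

### 2.1. Summary

The locations lie in $\{0,\dots,2^q-1\}^d$. The method has an integer tuning parameter $p$, and we set $\rho=p^2$ and $\delta=2^{-p}$. There are four steps.

**(I)** We split the kernel into $q+1$ bands, one for each dyadic scale.

**(II)** We represent each band by piecewise polynomials on the dyadic cells of its scale.

**(III)** We peel off the bands one at a time, using small linear systems on windows of cells.

**(IV)** We color the cells. After an update, we recompute at most one cell of each color on each level.

### 2.2. (I): Splitting the kernel

Let band $0$ be $[1,\infty)$, let band $j$ be $[4^{-j},4^{1-j})$ for $0<j<q$, and let band $q$ be $[0,4^{1-q})$. Write $k_j$ for the integral (1.1) restricted to band $j$, and $K_j$ for its kernel matrix. Put

$$
\Theta_{-1}=D,\qquad \Theta_j=\Theta_{j-1}+K_j .
$$

Then $\Theta_q=\Theta$. If the process is written as a sum of independent fields with covariances $k_j$, then $\Theta_j$ is the covariance of the data conditional on all fields coarser than level $j$.

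### 2.3. (II): Nested basis

The *cells* of level $j$ are the cubes $2^j(m+[0,1)^d)$ with $m\in\mathbb Z^d$. The distance between two cells of one level is the $\ell^\infty$ distance between their indices $m$. We keep only the *occupied* cells, meaning those that contain an observation.

A cell of level $0$ has one *node*, its lattice point, and the associated basis function is the indicator of the cell. A cell of level $j\ge1$ has $p^d$ tensor-product Chebyshev nodes. The associated basis functions are the Lagrange polynomials, extended by zero outside the cell.

Let $I_j$ be the set of nodes of occupied cells on level $j$, and let $\lambda_z$ be the basis function of node $z$. Define

$$
(V_j)_{az}=\lambda_z(x_a),\qquad (C_j)_{zz'}=k_j(z,z'),\qquad (T_{j+1})_{zw}=\lambda_w(z),
$$

where $z,z'\in I_j$ and $w\in I_{j+1}$. Each $C_j$ is positive semidefinite. Interpolation reproduces polynomials, so $V_{j+1}=V_jT_{j+1}$. We approximate $\Theta_j$ by

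$$
\tilde\Theta_{-1}=D,\qquad \tilde\Theta_j=\tilde\Theta_{j-1}+V_jC_jV_j^\top .
$$

### 2.4. (III): Peeling

For $f\in\mathbb R^n$, define

$$
B_j=V_j^\top\tilde\Theta_{j-1}^{-1}V_j,\qquad R_j=(I+B_jC_j)^{-1},\qquad f^{(j)}=V_j^\top\tilde\Theta_{j-1}^{-1}f .
$$

Lemma A.2 shows that

$$
B_{j+1}=T_{j+1}^\top R_jB_jT_{j+1},\qquad f^{(j+1)}=T_{j+1}^\top R_jf^{(j)}, \tag{2.1}
$$

$$
f^\top\tilde\Theta_q^{-1}g=f^\top D^{-1}g-\sum_{j=0}^{q}(f^{(j)})^\top C_jR_j\,g^{(j)} . \tag{2.2}
$$

The recursion starts from the diagonal matrix $B_0$, which contains the sum of the noise precisions at each location.

We evaluate (2.1) and (2.2) locally, and mark computed quantities with hats. Let $\operatorname{trunc}$ set to zero all entries between cells at distance greater than $\rho$. The matrices $\hat C_j$ and $\hat T_j$ approximate $\operatorname{trunc}C_j$ and $T_j$ entrywise to accuracy $\delta$, and retain their zero blocks.

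For an occupied cell $Q$, its *window* $W$ consists of the nodes of occupied cells within distance $3\rho$ of $Q$. Let $E_Q$ be the columns of the identity indexed by the nodes of $Q$. The columns of $\hat R_j$ that belong to $Q$ vanish outside $W$, and on $W$ they are

$$
(\hat R_j)_{WQ}=\bigl(I+(\hat B_j)_{WW}(\hat C_j)_{WW}\bigr)^{-1}(E_Q)_W . \tag{2.3}
$$

We then set

$$
\hat B_{j+1}=\operatorname{trunc}\bigl(\hat T_{j+1}^\top\hat R_j\hat B_j\hat T_{j+1}\bigr),\qquad 
\hat f^{(j+1)}=\hat T_{j+1}^\top\hat R_j\hat f^{(j)} . \tag{2.4}
$$

The results of (2.3) and (2.4) are rounded to multiples of $\delta$. On level $0$, we round the contribution of each observation before summing, so that a deletion cancels an insertion exactly.

### 2.5. (IV): Coloring, updates, and queries

Let $y$ be the vector of observed values. For each occupied cell we store a *record*, consisting of its rows of $\hat B_j$ and its entries of $\hat y^{(j)}$. Two cells of one level have the same *color* if their indices agree modulo $20\rho+1$.

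**Algorithm 2.1** (insertion or deletion of an observation at $x$).

1. Update the record of the level-$0$ cell containing $x$.
2. For $j=1,\dots,q$ and for each color:
   1. Find the cell $Q$ of that color within distance $10\rho$ of the level-$j$ cell containing $x$.
   2. If $Q$ is occupied, recompute its record from level $j-1$ by (2.3) and (2.4). Otherwise, remove its record if there is one.

To compute $(\Theta^{-1})_{ab}$ or $(\Theta^{-1}y)_a$, we evaluate (2.2) with hats, taking $f=e_a$ and either $g=e_b$ or $g=y$. The vectors derived from $e_a$ and $e_b$ are generated during the query by (2.4). All other queries reduce to these two.

## 3. Theoretical results

### 3.1. Setting

Fix integers $d,q\ge1$ and $N\ge3$, and put $L=d+q+\lceil\log_2N\rceil$. The kernel has the form (1.1), normalized so that $\mu$ has mass at most one. An observation is a triple $(x_a,y_a,\sigma_a^2)$ with

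$$
x_a\in\{0,\dots,2^q-1\}^d,\qquad |y_a|\le N,\qquad N^{-1}\le\sigma_a^2\le N .
$$

Numerical inputs are rationals of length polynomial in $L$. There are $n\le N$ observations, locations may repeat, and $D=\operatorname{diag}(\sigma_a^2)$.

We assume that each $k_j$ can be evaluated to $b$ bits in time polynomial in $b$ and $L$. This is clear for the squared exponential kernel, where $\mu$ is a point mass. The Matérn kernels have densities proportional to $t^{-\nu-1}e^{-\kappa^2/(4t)}$, and the inverse multiquadrics have densities proportional to $t^{\beta-1}e^{-ct}$. For fixed $\nu,\beta>0$ and parameters $\kappa,c$ of length polynomial in $L$, Gauss quadrature on dyadic intervals gives the required evaluation.

Running times count bit operations. Unless stated otherwise, the constants in $O(\cdot)$ depend only on the cost of evaluating the kernel.

**Remark 3.1.** The lattice only expresses that coordinates have finitely many digits. Suppose the kernel is a Hölder continuous function of the distance, with exponent $\gamma$ and constant $A^\gamma$, and the points form a set of diameter $\Delta$. Rounding to a lattice with $q=O(\log(2+dA\Delta)+\gamma^{-1}\log N)$ changes each kernel value by at most $N^{-10}$. No lower bound on the separation of the points is needed.

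### 3.2. Screening at arbitrary locations

Our first theorem supplies the locality on which the method depends. It does not involve the dimension.

**Theorem 3.2.** *Let $x_1,\dots,x_n\in\mathbb R^d$ be arbitrary, with $n\le N$. Let $D$ be diagonal with entries at least $1/N$. If $\mu$ has mass at most one and is supported in $[\ell^{-2},\infty)$, then*

$$
\bigl|(K+D)^{-1}_{ab}\bigr|\le 2N\exp\left(-\frac{|x_a-x_b|}{\ell\sqrt{\log(3N)}}\right).
$$

*Proof.* See Section A.2.

For Matérn kernels of fractional order, we do not claim that $\Theta^{-1}$ itself is nearly sparse. We apply the theorem to each $\Theta_j$, with $\ell=2^j$.

### 3.3. Regression

The posterior mean and covariance are

$$
m(x)=k_x^\top\Theta^{-1}y,\qquad \Sigma(x,x')=k(x,x')-k_x^\top\Theta^{-1}k_{x'},\qquad k_x=(k(x_a,x))_a .
$$

**Theorem 3.3.** *In the setting of Section 3.1, a deterministic data structure processes any sequence of at most $N$ insertions and deletions, starting from no observations. At any time, it returns each of the following to absolute accuracy $1/N$:*

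1. *any entry of $\Theta^{-1}$ or of $\Theta^{-1}y$;*
2. *$m(x)$ and $\Sigma(x,x')$, for any lattice points $x,x'$;*
3. *$\log\det\Theta$ and $y^\top\Theta^{-1}y$.*

*Each update and each query takes $L^{O(d)}$ bit operations in the worst case. The memory is $(n+1)L^{O(d)}$ bits.*

*Proof.* See Section A.3.

**Corollary 3.4.** *The vector $\Theta^{-1}y$, the diagonal of $\Theta^{-1}$, and $\log\det\Theta$ can be computed to entrywise accuracy $1/N$ in time $nL^{O(d)}$. This remains true for noise variances in $[0,N]$, provided that $\Theta\succeq I/N$.*

*Proof.* See Section A.4.

For fixed $d$, this time is $n\operatorname{polylog}(2^qN)$. If $q$ and $\log N$ are polylogarithmic in $n$, it is $n^{1+o(1)}$ for all $d=o(\log n/\log\log n)$.

### 3.4. Splines and multiquadrics

Fix $\beta>0$ and let $r=\lfloor\beta\rfloor+1$. For $0\le c\le N$, define

$$
\psi(s)=\begin{cases}(-1)^r(c+s)^\beta,&\beta\notin\mathbb N,\\ (-1)^r(c+s)^\beta\log(c+s),&\beta\in\mathbb N,\end{cases}
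\qquad \Psi_{ab}=\psi(|x_a-x_b|^2).
$$

Thin-plate splines correspond to $(\beta,c)=(1,0)$, and multiquadrics to $\beta=1/2$.

Let $Z\subset\mathbb R^n$ be the orthogonal complement of the polynomials of degree less than $r$, evaluated at the locations. The kernel coefficients of the interpolant of $y$ form the vector $\alpha\in Z$ with $\Psi\alpha-y\perp Z$.

**Corollary 3.5.** *Fix $d$ and $\beta$. If $u^\top\Psi u\ge|u|^2/N$ for all $u\in Z$, then $\alpha$ can be computed to accuracy $1/N$ in time $nL^{O(1)}$.*

*Proof.* See Section A.4.

### 3.5. Determinantal point processes

Given weights $w_a\in[1/N,N]$, the associated L-ensemble selects $S\subset\{1,\dots,n\}$ with probability proportional to $\det(K_{SS})\prod_{a\in S}w_a$.

**Corollary 3.6.** *This distribution can be sampled to total variation distance $1/N$ in time $nL^{O(d)}$.*

*Proof.* See Section A.4.

### 3.6. Convex losses

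Theorem 3.2 is uniform in the noise variances, which lets us apply it to nonlinear problems. Here we take $k(x,x')=e^{-|x-x'|^2}$, with reproducing kernel Hilbert space $\mathcal H$, and allow arbitrary rational locations of length polynomial in $L$. Rescaling the locations accounts for the bandwidth.

**Theorem 3.7.** *Let $\varphi_1,\dots,\varphi_n$ be convex, $N$-Lipschitz functions on $\mathbb R$ that can be evaluated in polynomial time, where $n\le N$. Let $f_\star$ minimize*

$$
\tfrac12\|f\|_{\mathcal H}^2+\sum_a\varphi_a(f(x_a)).
$$

*After $nL^{O(d)}$ operations of preprocessing, $f_\star(x)$ can be evaluated to accuracy $1/N$ at any $x$ in time $L^{O(d)}$.*

*Proof.* See Section A.5.

This covers soft-margin support vector machines without an offset, as well as kernel logistic regression and quantile regression.

## Appendix A. Proofs

### A.1. Prior results

We use three classical facts.

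**Chebyshev interpolation** [21]. Consider interpolation on $[-1,1]$ at the $p$ zeros of the Chebyshev polynomial of degree $p$. The absolute values of the Lagrange polynomials sum to at most $1+\frac2\pi\log p\le p$. The interpolation error for a function $g$ is at most $2^{1-p}\|g^{(p)}\|_\infty/p!$.

**Exact linear algebra** [11, Chapter 1]. A rational matrix can be inverted in time polynomial in its encoding length.

**Convex minimization** [11, Chapter 4]. Let a convex Lipschitz function on a ball be given by an approximate evaluation oracle. It can be minimized to accuracy $\eta$ with a number of oracle calls and bit operations that is polynomial in the dimension and in the logarithms of the radius, the Lipschitz constant, and $1/\eta$.

Throughout, $\|\cdot\|$ denotes the spectral norm.

### A.2. Proof of Theorem 3.2

Put $\Lambda=\log(3N)$. Fix $v\in\mathbb R^d$ with $|v|=1/(\ell\sqrt\Lambda)$, and let $E=\operatorname{diag}(e^{v\cdot x_a})$. For $t\ge\ell^{-2}$, let $G_t$ be the matrix with entries $e^{-t|x_a-x_b|^2}$.

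If $\xi$ is a centered Gaussian vector with covariance $2tI$, then $\mathbb E\,e^{i\xi\cdot z}=e^{-t|z|^2}$. Completing the square, with $z=x_a-x_b$, gives

$$
(EG_tE^{-1})_{ab}=e^{-t|z|^2+v\cdot z}=e^{|v|^2/(4t)}\,\mathbb E\,e^{i\xi\cdot(z-v/(2t))}.
$$

Therefore, for $u\in\mathbb R^n$,

$$
u^\top EG_tE^{-1}u=e^{|v|^2/(4t)}\,\mathbb E\left[\cos(\theta)\,\Bigl|\sum_a u_ae^{i\xi\cdot x_a}\Bigr|^2\right],\qquad \theta=\frac{\xi\cdot v}{2t}.
$$

The integrand is nonnegative when $|\theta|\le\pi/2$, and it is always at least $-n|u|^2$. The variable $\theta$ is a centered Gaussian with variance $|v|^2/(2t)\le1/(2\Lambda)$. Hence

$$
\mathbb P(|\theta|>\pi/2)\le2e^{-\pi^2\Lambda/4}\le\frac{2}{9N^2}.
$$

Since $e^{|v|^2/(4t)}\le2$ and $n\le N$, we obtain $u^\top EG_tE^{-1}u\ge-|u|^2/(2N)$.

Integrate this inequality against $\mu$, and use $EDE^{-1}=D$. The result is

$$
u^\top E(K+D)E^{-1}u\ge\frac{|u|^2}{2N}\qquad\text{for all }u\in\mathbb R^n.
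$$

It follows that $\|E(K+D)^{-1}E^{-1}\|\le2N$, and so

$$
|(K+D)^{-1}_{ab}|\le2Ne^{-v\cdot(x_a-x_b)}.
$$

Choosing $v$ in the direction of $x_a-x_b$ proves the theorem. ∎

### A.3. Proof of Theorem 3.3

We take $p=c_0L^3$, where $c_0$ is a sufficiently large absolute constant, and put $H=LNp^d$.

We call a quantity *moderate* if its norm is at most $H^c$, and *negligible* if its norm is at most $H^c\delta$. Here $c$ denotes an absolute constant, independent of $c_0$ and of the level, whose value may change between occurrences. Every matrix below has at most $H$ rows and columns, so entrywise bounds and norm bounds give the same two notions.

The entries of $V_j$ and $T_j$ are at most $p^d$ in absolute value, and those of $C_j$ are at most one. Also, $\Theta_j,\tilde\Theta_j\succeq I/N$. Hence all these matrices are moderate, as are $\Theta_j^{-1}$, $\tilde\Theta_j^{-1}$, and $B_j$. So is $f^{(j)}$, when $f$ is $y$ or a standard basis vector.

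We first bound the interpolation error.

**Lemma A.1.** *For every $j$, the matrix $\tilde\Theta_j^{-1}-\Theta_j^{-1}$ is negligible.*

*Proof.* On level $0$ we have $K_0=V_0C_0V_0^\top$ exactly.

Let $j\ge1$, let $t$ lie in band $j$, and rescale a pair of level-$j$ cells to $[-1,1]^d\times[-1,1]^d$. As a function of any one of the $2d$ coordinates, $e^{-t|x-x'|^2}$ is a constant in $[0,1]$ times

$$
g(s)=e^{-\tau(s-s_0)^2},\qquad s_0\in\mathbb R,\quad \tau=4^{j-1}t\le1 .
$$

We have $|g|\le e^4$ on the strip $|\operatorname{Im}s|\le2$. Cauchy's estimate gives $|g^{(p)}|\le e^4\,p!\,2^{-p}$ on the real line. The interpolation error in this coordinate is thus at most $2e^44^{-p}$.

Interpolating in one coordinate after another gives a total error of at most $4de^4p^{2d}4^{-p}$. After integration in $t$, this shows that $K_j-V_jC_jV_j^\top$ is negligible. Now sum over the at most $L$ levels, and use

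$$
\tilde\Theta_j^{-1}-\Theta_j^{-1}=\tilde\Theta_j^{-1}(\Theta_j-\tilde\Theta_j)\Theta_j^{-1}.\qquad ∎
$$

For positive semidefinite $B$ and $C$, the identity

$$
(I+BC)^{-1}=I-B^{1/2}(I+B^{1/2}CB^{1/2})^{-1}B^{1/2}C
$$

shows that $I+BC$ is invertible, with

$$
\|(I+BC)^{-1}\|\le1+\|B\|\,\|C\| . \tag{A.1}
$$

In particular, $R_j$ exists and is moderate.

**Lemma A.2.** *Equations (2.1) and (2.2) hold. Moreover, $R_j=I-M_jC_j$, where $M_j=V_j^\top\tilde\Theta_j^{-1}V_j$.*

*Proof.* The resolvent identity gives

$$
\tilde\Theta_{j-1}^{-1}=\tilde\Theta_j^{-1}+\tilde\Theta_{j-1}^{-1}V_jC_jV_j^\top\tilde\Theta_j^{-1}. \tag{A.2}
$$

Multiplying on the left by $V_j^\top$, we find $V_j^\top\tilde\Theta_j^{-1}=R_jV_j^\top\tilde\Theta_{j-1}^{-1}$. Together with $V_{j+1}=V_jT_{j+1}$, this proves (2.1).

It also gives $M_j=R_jB_j$, so that $R_j=I-R_jB_jC_j=I-M_jC_j$. Finally, (A.2) yields

$$
f^\top\tilde\Theta_{j-1}^{-1}g-f^\top\tilde\Theta_j^{-1}g=(f^{(j)})^\top C_jR_jg^{(j)} ,
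$$

and summation over $j$ proves (2.2). ∎

We next transfer the screening estimate to the nested basis.

**Lemma A.3.** *The entries of $B_j$ and $C_j$ between cells at distance greater than $\rho$ are negligible. So are the entries of $R_j$ between cells at distance greater than $2\rho$.*

*Proof.* Level $q$ has at most one occupied cell, so assume $j<q$. Points in cells at distance greater than $\rho$ are at Euclidean distance at least $2^j\rho$. Since $t\ge4^{-j}$ in band $j$, the corresponding entries of $C_j$ are at most $e^{-\rho^2}$.

Theorem 3.2 applies with $\ell=2^j$ to both $\Theta_{j-1}$ and $\Theta_j$. For observations in such a pair of cells, the entries of both inverses are at most

$$
2N\exp\bigl(-\rho/\sqrt{\log(3N)}\bigr)\le2Ne^{-p}.
$$

By Lemma A.1, the same entries of $\tilde\Theta_{j-1}^{-1}$ and $\tilde\Theta_j^{-1}$ are negligible.

Each column of $V_j$ is supported on the observations in one cell. The entries of $B_j$ and $M_j$ at distance greater than $\rho$ are therefore negligible. The claim for $R_j$ follows from $R_j=I-M_jC_j$. ∎

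The next lemma controls the propagation of errors. It plays the role that the bound on the number of supernodal colors plays in [23].

**Lemma A.4.** *All systems (2.3) are nonsingular. For $f=e_a$ and $g\in\{e_b,y\}$, the value of (2.2) computed with hats differs from $f^\top\Theta^{-1}g$ by at most $2^{-p/2}$.*

*Proof.* Let $\varepsilon_j$ be the largest of the errors in $\hat B_j$, $\hat f^{(j)}$, and $\hat g^{(j)}$. The error $\varepsilon_0$ is negligible. We fix a level $j$ and omit its index from the matrices.

Let $Q$ be an occupied cell with window $W$. The columns $X=RE_Q$ satisfy $X+BCX=E_Q$. By Lemma A.3, $X$ is negligible beyond distance $2\rho$ from $Q$, and $CX$ is negligible beyond distance $3\rho$. Thus both are negligible on $W^c$. Restricting the equation to $W$ gives

$$
(I+B_{WW}C_{WW})X_W=(E_Q)_W-B_{WW}C_{WW^c}X_{W^c}-B_{WW^c}(CX)_{W^c}, \tag{A.3}
$$

and the last two terms are negligible.

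The principal submatrices $B_{WW}$ and $C_{WW}$ are positive semidefinite. By (A.1), the matrix on the left of (A.3) has a moderate inverse. It differs from the matrix in (2.3) by at most $H^c(\varepsilon_j+\delta)$.

Suppose that $\varepsilon_j+\delta$ is less than a suitable fixed negative power of $H$. A Neumann series then shows that the matrix in (2.3) also has a moderate inverse. Comparing (2.3) with (A.3) for every $Q$, we get

$$
\|\hat R-R\|\le H^c(\varepsilon_j+\delta).
$$

The expressions in (2.4) are products of at most four factors, each close to a moderate one. Truncation does not increase entrywise errors, and by Lemma A.3 it changes the exact matrix $B_{j+1}$ negligibly. There is therefore an absolute constant $c_1$ such that

$$
\varepsilon_j+\delta\le H^{-c_1}\quad\Longrightarrow\quad\varepsilon_{j+1}+\delta\le H^{c_1}(\varepsilon_j+\delta). \tag{A.4}
$$

Now $(q+2)\log H=O(L^2\log p)$, while $p=c_0L^3$. For any fixed $c_2$, a large enough $c_0$ thus ensures $H^{c_2(q+2)}\delta\le2^{-p/2}$.

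Taking $c_2$ large, induction shows that the hypothesis of (A.4) holds on every level. It also shows that the errors in the terms of (2.2), together with the error from Lemma A.1, total at most $2^{-p/2}$. ∎

The last lemma justifies the use of the coloring.

**Lemma A.5.** *The record of a level-$j$ cell $Q$ depends only on the observations in level-$j$ cells within distance $10\rho$ of $Q$.*

*Proof.* This is clear for $j=0$. Suppose it holds on level $j$, and let $Q'$ be a child of a cell $Q$ of level $j+1$.

The rows of $\hat R_j$ that belong to $Q'$ are nonzero only in columns within distance $3\rho$. Each such column is determined by the records in its window. Thus the rows of $\hat R_j\hat B_j$ and of $\hat R_j\hat y^{(j)}$ that belong to $Q'$ depend only on the records within distance $6\rho$ of $Q'$.

By induction, these rows depend only on observations within distance $16\rho$ of $Q'$. On level $j+1$, those observations lie within distance $8\rho+1\le10\rho$ of $Q$. The individual blocks of $\hat T_{j+1}$ and $\hat C_j$ do not depend on the data. The claim now follows from (2.4). ∎

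*Proof of Theorem 3.3.* We run the construction with $2N$ in place of $N$, to leave room for temporary observations.

*Updates.* The cells within distance $10\rho$ of a given cell include exactly one of each color. By Lemma A.5, Algorithm 2.1 recomputes every record that can have changed. The records therefore always equal those that (2.3) and (2.4) define from the current observations. In particular, their errors do not accumulate over time.

A window has at most $(6\rho+1)^dp^d=L^{O(d)}$ nodes. Every number in a record is a moderate multiple of $\delta$, so it has $O(p)$ bits. We solve (2.3) exactly before rounding, and keep the records in a balanced search tree.

One record thus takes $L^{O(d)}$ operations to compute and $L^{O(d)}$ bits to store. An update computes at most $1+q(20\rho+1)^d$ records, and there are at most $(q+1)n$ records in all.

*Queries of type 1.* Let $f=e_a$. Then $\hat f^{(0)}$ is supported on the cell of $x_a$. If $\hat f^{(j)}$ is supported within distance $4\rho$ of the cell of $x_a$, then $\hat f^{(j+1)}$ is supported within distance $(4\rho+3\rho)/2+1\le4\rho$.

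Each term of (2.2) therefore involves only cells within distance $O(\rho)$ of the queried observations. The cost is $L^{O(d)}$, and Lemma A.4 gives the accuracy $2^{-p/2}$.

*Queries of type 2.* Temporarily insert observations at $x$ and $x'$, with value zero and noise variance one. Let $\Sigma_*$ and $m_*$ be the posterior covariance matrix and mean vector at these two points before the insertion.

By block inversion, the new $2\times2$ diagonal block of the inverse is $(I+\Sigma_*)^{-1}$. The two new entries of the solution vector are $-(I+\Sigma_*)^{-1}m_*$. We have $0\preceq\Sigma_*\preceq2I$ and $|m_*|\le N^{O(1)}$. Queries of type 1 thus determine $\Sigma_*$ and $m_*$ to accuracy $N^{O(1)}2^{-p/2}$. We then delete the temporary observations.

*Queries of type 3.* Inserting an observation with location $x$, value $y_0$, and noise variance $\sigma^2$ increases $\log\det\Theta$ by $\log s$, where

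$$
s=\sigma^2+\Sigma(x,x)\ge1/N .
$$

It increases $y^\top\Theta^{-1}y$ by $(y_0-m(x))^2/s$. We compute these increments just before an insertion and add them. For a deletion, we compute them just afterward and subtract them.

After at most $N$ updates, the accumulated error is $N^{O(1)}2^{-p/2}$. For large $c_0$, all the errors above are at most $1/N$. ∎

### A.4. Proofs of the corollaries

*Proof of Corollary 3.4.* Insert the observations, and then query the entries.

Suppose that only $\Theta\succeq I/N$ is known, and add $\eta=N^{-7}$ to each noise variance. This changes $\Theta^{-1}$ by at most $\eta N^2$, the solution by at most $\eta N^{7/2}$, and the log-determinant by at most $\eta N^2$. Apply Theorem 3.3 with $N^7$ in place of $N$. ∎

*Proof of Corollary 3.5.* We follow Micchelli's integral representation [18]. Constants may depend on $d$ and $\beta$. Differentiation and the Gamma integral show that, for some $\gamma>0$,

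$$
(-1)^r\psi^{(r)}(s)=\gamma\int_0^\infty t^{r-\beta-1}e^{-t(c+s)}\,\mathrm dt\qquad(s>0).
$$

For $0<t_0<1$, define

$$
\psi_0(s)=\gamma\int_{t_0}^\infty t^{-\beta-1}e^{-t(c+s)}\,\mathrm dt .
$$

The kernel $\psi_0(|x-x'|^2)$ has the form (1.1), with mass $O(t_0^{-\beta})$, and its bands can be evaluated by quadrature. Let $\Psi_0$ be its kernel matrix.

The $r$-th derivative of $\psi-\psi_0$ is $O(t_0^{r-\beta})$. On $[0,d4^q]$, the function $\psi-\psi_0$ is therefore within $O(4^{qr}t_0^{r-\beta})$ of a polynomial of degree less than $r$.

For $i<r$, each monomial of $|x-x'|^{2i}$ has degree less than $r$ in $x$ or in $x'$. The polynomial thus contributes nothing to the bilinear form on $Z\times Z$.

Let $\eta=N^{-7}$. For a suitable $t_0=(2^qN)^{-O(1)}$, the forms of $\Psi$ and $A=\Psi_0+\eta I$ on $Z\times Z$ differ in norm by at most $2\eta$. The vector $\alpha_0\in Z$ with $A\alpha_0-y\perp Z$ then satisfies

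$$
|\alpha-\alpha_0|\le4\eta N^2|y|\le\frac1{2N}.
$$

By exact elimination, select linearly independent columns of monomial values that span $Z^\perp$. They form an integer matrix $P$ with $O(1)$ columns, and

$$
\alpha_0=A^{-1}y-A^{-1}P(P^\top A^{-1}P)^{-1}P^\top A^{-1}y .
$$

Since $\det(P^\top P)\ge1$, the matrices $P^\top P$, $A$, and $P^\top A^{-1}P$ and their inverses all have norm $(2^qN)^{O(1)}$. It therefore suffices to perform $O(1)$ solves with $A$ to accuracy $(2^qN)^{-O(1)}$. After rescaling $A$, these are provided by Corollary 3.4, with $(2^qN)^{O(1)}$ in place of $N$. ∎

*Proof of Corollary 3.6.* Let $\eta=N^{-4}$ and replace $K$ by $K'=K+\eta I$. The unnormalized weight of each set does not decrease. With $F=\operatorname{diag}(\sqrt{w_a})$, the sum of these weights is $\det(I+FKF)$, and it grows by a factor of at most $(1+\eta N)^n$. The distribution thus changes by at most $n\eta N\le N^{-2}$ in total variation.

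We use the standard sequential sampler. Suppose that the indices in $S$ have been accepted and those in $U$ are undecided. Let $\Theta$ be the principal submatrix of $K'$ on $S\cup U$, with $1/w_a$ added to the diagonal for each $a\in U$. Expanding the determinant gives

$$
\sum_{U'\subset U}\det\bigl(K'_{S\cup U',\,S\cup U'}\bigr)\prod_{b\in S\cup U'}w_b=\det(\Theta)\prod_{b\in S\cup U}w_b .
$$

By Cramer's rule, the conditional probability of rejecting $a\in U$ is $(\Theta^{-1})_{aa}/w_a$.

A rejection deletes observation $a$. An acceptance deletes it and reinserts it with noise variance $\eta$. Theorem 3.3, with a fixed power of $N$ in place of $N$, implements each decision with a probability error of at most $N^{-3}$. There are at most $3n$ updates, and the total variation error is at most $2N^{-2}\le1/N$. ∎

### A.5. Proof of Theorem 3.7

Partition $\mathbb R^d$ into unit cubes, and let $\varrho=c_3L^2$ for a large absolute constant $c_3$. For a cube with center $z$, let $f_z$ minimize the objective restricted to the observations with $|x_a-z|\le\varrho$. Let $J$ be the set of all other observations. We show that $f_z$ approximates $f_\star$ on the cube, and then that $f_z$ can be computed quickly.

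*Locality.* The optimality conditions give

$$
f_\star=\sum_a\alpha_ak(x_a,\cdot),\qquad -\alpha_a\in\partial\varphi_a(f_\star(x_a)).
$$

They give a corresponding expansion of $f_z$, with coefficients $\alpha'_a$ that vanish on $J$. Put $u=\alpha-\alpha'$ and $g=f_\star-f_z$. Then $|u_a|\le2N$. Monotonicity of subdifferentials gives $u_ag(x_a)\le0$ for $a\notin J$.

Let $S=\{a\notin J:u_a\ne0\}$, and put $h_a=-g(x_a)/u_a\ge0$ for $a\in S$. With $\eta=N^{-9}$, define

$$
\Theta=K_{SS}+\operatorname{diag}(h)+\eta I .
$$

By the definition of $h$, we have $\Theta u_S=\eta u_S-K_{SJ}u_J$. Write $k_S$ and $k_J$ for the restrictions of $(k(x_a,x))_a$ to $S$ and $J$. Then

$$
g(x)=\eta\,k_S^\top\Theta^{-1}u_S-k_S^\top\Theta^{-1}K_{SJ}u_J+k_J^\top u_J . \tag{A.5}
$$

Positive definiteness gives $k_S^\top\Theta^{-1}k_S\le k(x,x)=1$. By the Cauchy–Schwarz inequality, the first term of (A.5) is at most $\sqrt\eta\,|u_S|\le2N^{-3}$ in absolute value.

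For the other terms, apply Theorem 3.2 with $\ell=1$ and with $1/\eta$ in place of $N$. Use also $e^{-s^2}\le e^{1-s}$. If $x$ lies in the cube, it is at distance at least $\varrho-\sqrt d$ from every observation in $J$. By the triangle inequality, the last two terms of (A.5) are bounded by

$$
N^{O(1)}\exp\left(-\frac{\varrho-\sqrt d}{\sqrt{\log(3/\eta)}}\right).
$$

For large $c_3$, we conclude that $|g|\le1/(2N)$ on the cube.

*Local minimization.* For multi-indices $\nu\in\mathbb N_0^d$, define the features

$$
\Phi_\nu(x)=e^{-|x-z|^2}\sqrt{2^{|\nu|}/\nu!}\;(x-z)^\nu .
$$

They satisfy $\sum_\nu\Phi_\nu(x)\Phi_\nu(x')=k(x,x')$. Thus $f_z=\langle w_\star,\Phi\rangle$, where $w_\star\in\ell^2$ minimizes the $1$-strongly convex function

$$
\tfrac12|w|^2+\sum_{a\notin J}\varphi_a(\langle w,\Phi(x_a)\rangle).
$$

The optimality conditions give $|w_\star|\le N^2$.

The features of degree at least $M$ have total squared norm $\mathbb P(Y\ge M)$, where $Y$ is a Poisson variable with mean $2|x-z|^2$. For $|x-z|\le\varrho$, this is at most $2^{-M}\mathbb E\,2^Y\le2^{-M}e^{2\varrho^2}$. With $M=\lceil6\varrho^2\rceil$, it is at most $2^{-M/2}$.

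Truncating $w_\star$ to degrees below $M$ therefore raises the objective by at most $N^42^{-M/4}$. Minimize over the ball of radius $N^2$ in this truncated space, to accuracy $2^{-M/4}$. By strong convexity, the result is within $1/(4N)$ of $w_\star$ when $c_3$ is large. Since $|\Phi(x)|=1$, the associated function is within $1/(4N)$ of $f_z$ everywhere.

The truncated space has dimension at most $M^d=L^{O(d)}$. By the convex minimization result in Section A.1, the cost for one cube is $L^{O(d)}$ times the number of observations that it uses.

Each observation is used by at most $(2\varrho+1)^d$ cubes, so the total cost is $nL^{O(d)}$. Cubes that use no observations have $f_z=0$ and need not be stored. A query looks up its cube and evaluates the stored expansion. ∎
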